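\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{definition}{subsection}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lag}{Lag}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}

\begin{document}
\title[Stable components of Anosov representations]{Stable Components of Anosov Representations of Free Groups into $\Sp(2n,\R)$}
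\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider representations of a free group into $\Sp(2n,\R)$ which are Anosov with respect to the stabilizer of a Lagrangian, and classify their connected components up to direct sum with Schottky representations. The symplectic rotation number is a complete invariant. The rotation numbers that occur for even $n$ are exactly the integral combinations of Brooks' counting quasimorphisms.

As an application, stable commutator length in free groups is computed by rotation numbers of Anosov representations, each normalized by its defect.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Anosov Representations of Free Groups and Their Invariants}

Anosov representations \cite{Lab,GW12} form an open subset of the representation variety. In general this set is not a union of components of the variety, and it is a basic problem to find its own components and invariants which separate them. Guichard and Wienhard began the systematic study of such invariants in \cite{GW10}. For closed surface groups, Kassel and Nolte \cite{KN} have recently determined the Toledo invariants of the representations into $\Sp(2n,\R)$ that are Anosov with respect to the stabilizer of a Lagrangian.

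For a free group the representation variety is connected, so all components come from the Anosov condition. They are classical for $\SL(2,\R)$; see \cite{ABY} for the related case of $\SL(2,\R)$-cocycles. In higher rank, the \emph{maximal} representations of a surface of genus $g$ with $b\geq1$ boundary components are well understood: Strubel \cite{Str} showed that they form $2^{2g+b-1}$ components, distinguished by signs of determinants (see also \cite{AGRW}). For general Anosov representations of a free group with $n\geq 2$ we know of no earlier classification, and of no description of the invariants that occur.

In this paper we give a complete invariant for the components up to stabilization (Theorem \ref{ThmClass}) and determine all its values (Theorem \ref{ThmReal}).

Let $F$ be the free group on $a_1,\dots,a_r$, where $r\geq2$.

\begin{definition}\label{DefAnosov}
A representation $\rho:F\to\Sp(2n,\R)$ is \emph{Anosov} if there are $c,\kappa>0$ such that the $n$-th largest singular value of $\rho(\gamma)$ is at least $ce^{\kappa|\gamma|}$ for all $\gamma\in F$. We write $\A_n$ for the space of these representations, and call the elements of $\A_1$ \emph{Schottky representations}.

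Two elements $\rho,\rho'\in\A_n$ are \emph{stably equivalent} if $\rho\oplus\rho''$ and $\rho'\oplus\rho''$ lie in the same component of $\A_{n+k}$ for some $k$ and some $\rho''\in\A_k$.
\end{definition}

Our invariant is the following. Since $F$ is free, $\rho$ has a lift $\tilde\rho$ to the universal cover of $\Sp(2n,\R)$, which acts on the universal cover of the Lagrangian Grassmannian $\Lag$. For $\gamma\neq1$ the matrix $\rho(\gamma)$ has an attracting Lagrangian $\ell_\gamma$, and $\tilde\rho(\gamma)$ moves the lifts of $\ell_\gamma$ by an element of $\pi_1(\Lag)\cong\Z$. This integer is the \emph{rotation number} $\rot_\rho(\gamma)$.

The function $\rot_\rho$ is a homogeneous quasimorphism. Its coboundary represents a fixed non-zero multiple of the bounded K\"ahler class of $\rho$ \cite{BG,BIW}. A change of lift adds an arbitrary element of $2\Hom(F,\Z)$.

\begin{theorem}\label{ThmClass}
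There is a direct sum $\tau$ of Schottky representations, depending only on $F$, such that for all $n$ and all $\rho,\rho'\in\A_n$ the following are equivalent.
\begin{enumerate}
\item $\rho$ and $\rho'$ are stably equivalent.
\item $\rot_\rho=\rot_{\rho'}$ for suitable lifts.
\item $\rho$ and $\rho'$ have the same bounded K\"ahler class, and for every $i$ the determinants of $\rho(a_i)$ and $\rho'(a_i)$ on their attracting Lagrangians have the same sign.
\item For all large $k$, the representations $\rho\oplus\tau^{\oplus k}$ and $\rho'\oplus\tau^{\oplus k}$ are joined by a path of Anosov representations.
\end{enumerate}
\end{theorem}

To describe the values of the invariant, let $u\ne1$ be a reduced word and $w$ a cyclically reduced word. Let $h_u(w)$ be the number of occurrences of $u$ in one period of $w^\infty$, minus the number of occurrences of $u^{-1}$. Extended by conjugation invariance, $h_u$ is the homogeneous \emph{counting quasimorphism} of Brooks \cite{Bro}. Let $\B$ be the group of finite integral combinations of the $h_u$. It contains $\Hom(F,\Z)$. Fix the rotation number $\phi_0$ of one Schottky representation.

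\begin{theorem}\label{ThmReal}
A function on $F$ is the rotation number of an element of $\A_n$ for some even $n$ if and only if it belongs to $\B$. It is the rotation number of an element of $\A_n$ for some odd $n$ if and only if it belongs to $\phi_0+\B$.
\end{theorem}

In Section \ref{SecApp} we draw two consequences. The first identifies the Grothendieck group of the components. The second concerns stable commutator length. Write $\df(\psi)=\sup_{g,h}|\psi(gh)-\psi(g)-\psi(h)|$ for the defect of a quasimorphism.

\begin{theorem}\label{ThmScl}
For every $w\in[F,F]$,
\[
\scl(w)=\sup_\rho\frac{\rot_\rho(w)}{2\df(\rot_\rho)},
\]
where $\rho$ ranges over the Zariski dense elements of $\bigcup_n\A_n$ with $\df(\rot_\rho)\neq0$.
\end{theorem}

Calegari \cite{Faces} showed that the rotation number of a hyperbolic structure computes $\scl(w)$ when $w$ virtually bounds a positively immersed surface. Theorem \ref{ThmScl} applies to all words. The normalization is by the defect, which can be much smaller than the rank, and we do not claim that the supremum is attained.

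\subsection{More on the Invariants}

For $n=1$ the rotation number counts, up to a homomorphism and a factor $\frac12$, the left and right turns of a closed path in a ribbon graph. Theorem \ref{ThmReal} says that in higher rank the turns may be replaced by any rule which looks at a bounded piece of the path.

By Theorem \ref{ThmClass} a bounded K\"ahler class carries at most $2^r$ stable equivalence classes in $\A_n$. For a surface group $r=2g+b-1$, so this is the number that Strubel found, without stabilization, in the maximal case. We do not decide whether the stabilization in Theorem \ref{ThmClass} can be dropped for $n\geq2$.

The proofs replace a representation by a family of block Jacobi operators, one for each bi-infinite reduced word. The Anosov condition becomes invertibility and the rotation number becomes a signature. This is the point of view of gap labelling \cite{Joh,Bel}, with one extra feature: reading a word backwards changes the sign of the operator. Homotopy classes of such ``odd'' operators are the subject of Van Daele's K-theory \cite{VD}, but we classify ours by hand.

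The resulting homotopies pass through operators whose entries depend on many letters, and these do not come from representations. We return to representations by a form of Higman's linearization trick \cite{Hig}. This is the main reason for the stabilization.

\subsection{Guide for the reader}
Section \ref{SecPre} fixes notation and recalls known facts. In Section \ref{SecFormula} we introduce the operators and express the rotation number through them. Section \ref{SecDeform} classifies the operators up to stable homotopy, and Section \ref{SecLin} contains the linearization. Theorems \ref{ThmClass} and \ref{ThmReal} are proved in Section \ref{SecMain}, the applications in Section \ref{SecApp}.

\section{Preliminaries}\label{SecPre}

\subsection{Notations}
Let $S=\{a_1^{\pm1},\dots,a_r^{\pm1}\}$, and let $X\subset S^\Z$ be the Cantor set of reduced bi-infinite words. We picture $\omega\in X$ as a line with vertex set $\Z$, in which the edge $i$ from $i$ to $i+1$ reads $\omega_i$.

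At the vertex $i$ there are two \emph{half-edges}: $(i,+)$ with label $\omega_i$, and $(i,-)$ with label $\omega_{i-1}^{-1}$. The two labels are different. The edge $i$ consists of $(i,+)$ and $(i+1,-)$. Put
\[
(T\omega)_i=\omega_{i+1},\qquad(\iota\omega)_i=\omega_{-1-i}^{-1},\qquad\jmath=\iota T .
\]
The involution $\iota$ reverses the line about the vertex $0$, and $\jmath$ reverses it about the edge $0$. Neither has a fixed point.

For a function $f$ on $X$ and a cyclically reduced word $w$ let $f[w]=\sum_{i=0}^{|w|-1}f(T^iw^\infty)$. We call $f$ \emph{odd} if $f\circ\iota=-f$. The signature of a symmetric or Hermitian matrix, denoted by $\sgn$, is the number of positive minus the number of negative eigenvalues.

\begin{lemma}\label{LemCount}
Let $\mathcal C$ be the group of odd locally constant functions $X\to\Z$.
\begin{enumerate}
\item $\B$ consists of the functions $w\mapsto f[w]$ with $f\in\mathcal C$.
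\item If $f\in\mathcal C$ and $f[w]=0$ for all $w$, then $f=v-v\circ T^{-1}$ for a locally constant $v:X\to\Z$ with $v\circ\jmath=v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $U=\{\omega_0\cdots\omega_{|u|-1}=u\}$, then $f=1_U-1_U\circ\iota$ gives $h_u$. Conversely, $f\in\mathcal C$ is a function $c_u$ of the word $u=\omega_{-k}\cdots\omega_{k-1}$ for some $k$, and $c_{u^{-1}}=-c_u$. Hence $f[w]=\sum c_uh_u(w)$, with one term for each pair $\{u,u^{-1}\}$.

(2) View $f$ as a weight on the edges of the strongly connected graph whose vertices and edges are the reduced words of length $2k-1$ and $2k$. All directed cycles have weight zero, so $f$ has an integral potential. This gives $v$ with $f=v-v\circ T^{-1}$.

Since $f=-f\circ\iota$, the same equation holds for $v\circ\jmath$. Thus $v-v\circ\jmath$ is $T$-invariant, and it is constant because $T$ has a dense orbit. It changes sign under $\jmath$, so it vanishes.
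\end{proof}

\subsection{Anosov Representations}\label{SecAnosov}
By \cite{KLP,BPS}, Definition \ref{DefAnosov} agrees with the usual definition for the stabilizer of a Lagrangian. In particular $\A_n$ is open, and every $\rho\in\A_n$ has a continuous equivariant map $\xi:\partial F\to\Lag$ with two properties. Distinct points have transverse images, and there are $C,\kappa>0$ with
\begin{equation}\label{EqDecay}
\|\rho(s_0\cdots s_{k-1})^{-1}y\|\leq Ce^{-\kappa k}\|y\|\qquad\text{for }y\in\xi(s_0s_1\cdots).
\end{equation}
For $\omega\in X$ we put $\xi^+(\omega)=\xi(\omega_0\omega_1\cdots)$ and $\xi^-(\omega)=\xi^+(\iota\omega)$.

\subsection{The Souriau Index and the Rotation Number}\label{SecSouriau}
Write vectors of $\R^{2n}$ as pairs $(x,p)$ and let $L=\{x=0\}$. The Lagrangians transverse to $L$ are the graphs $\gr M=\{p=Mx\}$ of symmetric matrices. The Maslov index $\beta$ of a triple of Lagrangians is invariant under $\Sp(2n,\R)$ and bounded by $n$. We normalize it by
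\[
\beta(\gr M,\gr M',L)=\sgn(M'-M).
\]

The \emph{Souriau index} \cite{Sou,CK} is an antisymmetric integer-valued function $m$ on pairs of points of the universal cover $\widetilde\Lag$. It is invariant under $\widetilde\Sp(2n,\R)$ and satisfies
\begin{equation}\label{EqSouriau}
\beta(\ell_1,\ell_2,\ell_3)=m(\tilde\ell_1,\tilde\ell_2)+m(\tilde\ell_2,\tilde\ell_3)+m(\tilde\ell_3,\tilde\ell_1).
\end{equation}
On transverse pairs it is locally constant and congruent to $n$ modulo $2$. For a generator $z$ of the deck group, $m(z\tilde\ell,\tilde\ell')=m(\tilde\ell,\tilde\ell')+2$. The quotient of $\widetilde\Lag$ by $z^2$ is the space of oriented Lagrangians, and a generator of $\pi_1(\Sp(2n,\R))$ acts as $z^2$.

The limit
\[
\rot(\tilde g)=\lim_{k\to\infty}\frac{m(\tilde g^k\tilde\ell,\tilde\ell)}{2k}
\]
does not depend on $\tilde\ell$. It is a continuous homogeneous quasimorphism, additive under direct sums \cite{BG,CK}.

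If $g$ fixes $\ell$, then $\tilde g\tilde\ell=z^{\rot(\tilde g)}\tilde\ell$ (compare \cite[Section 3]{Str}). So this definition agrees with the one in the introduction, and
\begin{equation}\label{EqSign}
(-1)^{\rot(\tilde g)}\text{ is the sign of }\det(g|_\ell).
\end{equation}
Being continuous and integer-valued, $\rot_\rho(\gamma)$ is constant along lifted paths in $\A_n$.

\section{A Formula for the Rotation Number}\label{SecFormula}
The goal of this section is Proposition \ref{PropFormula}. It adapts to free groups two classical facts: Johnson's theorem on exponential dichotomies \cite{Joh}, and the relation between Maslov indices and tridiagonal matrices \cite{BL}.

\subsection{Parameters for Representations}
The matrices $g\in\Sp(2n,\R)$ with $gL$ transverse to $L$ form an open dense set. They correspond homeomorphically to the triples $(Z^+,B,Z^-)$ with $Z^\pm$ symmetric and $B$ invertible, by the usual generating function:
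\begin{equation}\label{EqGen}
(x,p)=g(x',p')\quad\Longleftrightarrow\quad p=Z^+x+Bx',\quad p'=Z^-x'-B^\top x .
\end{equation}
Here $gL=\gr Z^+$, and $g^{-1}$ corresponds to $(Z^-,-B^\top,Z^+)$.

\begin{definition}
A \emph{system} of size $n$ is a family $(Z_s,B_s)_{s\in S}$ of real $n\times n$ matrices with $Z_s^\top=Z_s$ and $B_{s^{-1}}=-B_s^\top$. It is \emph{regular} if all $B_s$ are invertible.
\end{definition}

A regular system defines a representation, in which $\rho(s)$ corresponds to $(Z_s,B_s,Z_{s^{-1}})$. We obtain in this way all $\rho$ with $\rho(s)L$ transverse to $L$ for every $s\in S$, and we call these representations regular as well. For a lift $\tilde\rho$ put
\[
\mu(s)=m(\tilde\rho(s)\tilde L,\tilde L).
\]
Since $\mu(s^{-1})=-\mu(s)$, this extends to a homomorphism $\mu:F\to\Z$.

\begin{lemma}\label{LemMu}
We have $\mu(a_i)\equiv n$ modulo $2$, and a change of lift adds an arbitrary multiple of $4$ to $\mu(a_i)$. For fixed $n$, the class of $\mu(a_i)$ modulo $4$ and the sign of $\det B_{a_i}$ determine each other.
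\end{lemma}
\begin{proof}
Only the last claim needs an argument. The set of graphs is contractible. Its lifts to $\widetilde\Lag$ are indexed by the value of $m(\cdot,\tilde L)$, and consecutive lifts induce opposite orientations on the graphs. By \eqref{EqGen}, the isomorphism $L\to\gr Z_s$ induced by $\rho(s)$ is $p'\mapsto x=-(B_s^\top)^{-1}p'$. So the orientation of $\rho(s)L$ is given by the sign of $\det(-B_s)$.
\end{proof}

\subsection{Local Operators}
A \emph{local operator} of size $N$ is a family $P=(P_\omega)_{\omega\in X}$ of operators on $\ell^2(\Z,\R^N)$ of the form
\[
(P_\omega x)_i=\sum_{|k|\leq R}P_k(T^i\omega)\,x_{i+k},
\]
with continuous matrix-valued coefficients $P_k$. Its norm is $\sup_\omega\|P_\omega\|$. Rectangular local operators are defined in the same way.

We call $P$ \emph{even} if $P_{-k}\circ\iota=P_k$ for all $k$, and \emph{odd} if $P_{-k}\circ\iota=-P_k$ for all $k$. Equivalently, $P_{\iota\omega}$ is $\pm P_\omega$ conjugated by the reflection $i\mapsto-i$. Parities multiply under composition and are preserved by adjoints.

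\begin{definition}
A local operator is \emph{admissible} if it is odd, self-adjoint and invertible with $\sup_\omega\|P_\omega^{-1}\|<\infty$. A \emph{homotopy} is a norm continuous path of admissible operators with bounded range $R$.
\end{definition}

Admissibility is an open condition among odd self-adjoint operators.

Let $P$ be admissible, let $w$ be cyclically reduced and let $|\zeta|=1$. On the sequences with $x_{i+|w|}=\zeta x_i$ the operator $P_{w^\infty}$ acts as a Hermitian matrix of size $N|w|$. By Fourier decomposition this matrix is invertible for every $\zeta$, so its signature $\sigma_P(w)$ does not depend on $\zeta$. The function $\sigma_P$ is homotopy invariant and additive under direct sums. Moreover $\sigma_P(w^k)=k\sigma_P(w)$.

The operator of a system is
\begin{equation}\label{EqH}
(H_\omega x)_i=\bigl(Z_{\omega_i}x_i+B_{\omega_i}x_{i+1}\bigr)-\bigl(Z_{\omega_{i-1}^{-1}}x_i+B_{\omega_{i-1}^{-1}}x_{i-1}\bigr).
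\end{equation}
It is odd and self-adjoint. We call the system admissible if $H$ is.

\begin{proposition}\label{PropFormula}
A regular representation $\rho$ is Anosov if and only if its operator $H$ is admissible. In this case, for every cyclically reduced word $w$,
\begin{equation}\label{EqFormula}
2\rot_\rho(w)=\mu(w)-\sigma_H(w).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{PropFormula}}
Let $p_i$ be the first bracket in \eqref{EqH} and put $y_i=(x_i,p_i)$. By \eqref{EqGen}, the equation $H_\omega x=f$ is equivalent to
\[
y_i=\rho(\omega_{i-1})^{-1}y_{i-1}+(0,f_i).
\]
We write $\gamma_i=\omega_0\cdots\omega_{i-1}$ for $i\geq0$.

Suppose that $\rho$ is Anosov and that $f$ is supported at $0$. Write $(0,f_0)=y^+-y^-$ with $y^\pm\in\xi^\pm(\omega)$. Take the orbit of $y^+$ for $i\geq0$ and the orbit of $y^-$ for $i<0$. By \eqref{EqDecay} and compactness of $X$, this solution decays exponentially with uniform constants. So $H_\omega$ has a uniformly bounded right inverse. As it is self-adjoint, $H$ is admissible.

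Conversely, suppose that $H$ is admissible. The entries of $H_\omega^{-1}$ decay exponentially away from the diagonal, uniformly in $\omega$, because this holds for inverses of banded operators \cite{DMS}.

Given $y\in\R^{2n}$, let $x$ be the solution of $H_\omega x=0$ with $y_0=y$, and let $x'=x1_{\{i\geq1\}}$. Then $H_\omega x'$ is supported on $\{0,1\}$. Let $x''$ be the $\ell^2$ solution of $H_\omega x''=H_\omega x'$. The sequences $x-x'+x''$ and $x'-x''$ solve the homogeneous equation and add up to $x$. They are $O(e^{-\kappa|i|}\|y\|)$ for $i\to+\infty$ and $i\to-\infty$ respectively.

Hence $\R^{2n}=E^++E^-$, where $E^\pm$ consists of the vectors whose orbits decay at $\pm\infty$. Both spaces are isotropic, since the symplectic form is preserved along orbits. They are therefore complementary Lagrangians, and $\rho(\gamma_k)^{-1}$ contracts $E^+$ by a uniform factor $Ce^{-\kappa k}$. Every reduced word is some $\gamma_k$, so $\rho$ is Anosov.

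It remains to prove \eqref{EqFormula}. Let $\omega=w^\infty$ and $\tilde L_i=\tilde\rho(\gamma_i)\tilde L$. Choose a Lagrangian $\ell$ transverse to all $L_i$, $i\geq0$. Write $\rho(\gamma_i)^{-1}\ell=\gr M_i$ and $Q_i=Z_{\omega_i}-M_i$. The matrix $Q_i$ is invertible because $\ell$ is transverse to $L_{i+1}$. By invariance and \eqref{EqSouriau},
\begin{equation}\label{EqTel}
\sgn Q_i=\beta(\ell,L_{i+1},L_i)=m(\tilde\ell,\tilde L_{i+1})+\mu(\omega_i)-m(\tilde\ell,\tilde L_i).
\end{equation}
On the other hand \eqref{EqGen} gives
\[
Q_{i+1}=Z_{\omega_{i+1}}-Z_{\omega_i^{-1}}-B_{\omega_i}^\top Q_i^{-1}B_{\omega_i}.
\]
So the $Q_i$ with $0\leq i<k|w|$ are the pivots in the block Gaussian elimination of $H_\omega$ restricted to this interval, with its first diagonal block replaced by $Q_0$. This matrix differs by a matrix of bounded rank from the periodic matrix that defines $\sigma_H(w^k)$. Summing \eqref{EqTel} we get
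\[
k\sigma_H(w)=k\mu(w)-m(\tilde\rho(w)^k\tilde L,\tilde\ell)+O(1).
\]
Divide by $k$ and let $k\to\infty$.\qed

\section{Deformations of Local Operators}\label{SecDeform}

\subsection{Stable Homotopy}
Fix distinct integers $z_s$, $s\in S$. Let $\Delta$ be the operator of the system $(z_s,0)$ of size one, that is, multiplication by $z_{\omega_i}-z_{\omega_{i-1}^{-1}}\neq0$. Put $\Theta=\Delta\oplus(-\Delta)$, and write $\Theta^k$ for the sum of $k$ copies. Note that $\sigma_\Theta=0$.

We write $P\approx P'$ if $P\oplus\Theta^k$ and $P'\oplus\Theta^k$ are homotopic for some $k$. Conjugation by a constant orthogonal matrix $O$ preserves the class of $P$, since $O\oplus\diag(\det O,1)$ lies in a connected group. Hence direct sum is well defined and commutative on classes.

We call a local operator \emph{pointwise} if it has range $R=0$. A pointwise admissible operator $D$ has a \emph{signature function} $f_D=\sgn D_0\in\mathcal C$, and $\sigma_D(w)=f_D[w]$. The values of $f_D$ have the parity of the size of $D$.

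The result of this section is the following.

\begin{proposition}\label{PropDeform}
Let $H$ and $H'$ be the operators of regular elements of $\A_n$.
\begin{enumerate}
\item There is a pointwise admissible operator $D$ with $H\oplus\Theta^{2n}\approx D$.
\item If $\sigma_H=\sigma_{H'}$, then $H\approx H'$.
\end{enumerate}
\end{proposition}

We will repeatedly use Schur complements.

\begin{lemma}\label{LemSchur}
Let $P=\left(\begin{smallmatrix}a&b\\b^*&c\end{smallmatrix}\right)$ be an odd self-adjoint local operator, and suppose that $c$ has a local inverse. Then $P$ is admissible if and only if $a-bc^{-1}b^*$ is. In that case $P$ is homotopic to $(a-bc^{-1}b^*)\oplus c$.
\end{lemma}
\begin{proof}
Consider $G_t^*PG_t$, $0\le t\le1$, for the even invertible operators $G_t=\left(\begin{smallmatrix}1&0\\-tc^{-1}b^*&1\end{smallmatrix}\right)$.
\end{proof}

\subsection{Pointwise Operators and Edge Operators}
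Order the two half-edges at each vertex by the values $z_s$ of their labels. This order does not depend on the direction of the line. It identifies square summable $\R^N$-valued functions on half-edges with $\ell^2(\Z,\R^{2N})$, compatibly with reversal.

A local operator on this space is an \emph{edge operator} if it is block diagonal, with one block for each edge acting on the two half-edges of that edge. An edge operator with diagonal blocks is pointwise.

\begin{lemma}\label{LemBlocks}
Two admissible pointwise operators of the same size are homotopic if their signature functions agree. Two admissible edge operators of the same size are homotopic through edge operators if corresponding blocks have the same signature. In particular, every admissible edge operator is homotopic through edge operators to a pointwise one.
\end{lemma}
\begin{proof}
Choose a clopen fundamental domain for $\iota$ in the first case, and for $\jmath$ in the second. An admissible operator of the given type is the same as a continuous map from this domain to the invertible symmetric matrices. Such a map is homotopic to a locally constant one. The invertible symmetric matrices of a given signature form a path connected set, which contains a diagonal matrix.
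\end{proof}

\begin{lemma}\label{LemPointwise}
If $D,D'$ are pointwise admissible operators of the same size and $\sigma_D=\sigma_{D'}$, then $D\approx D'$.
\end{lemma}
\begin{proof}
By Lemma \ref{LemCount} applied to $\frac12(f_D-f_{D'})$, the difference $f_D-f_{D'}$ is a finite sum of functions $\pm2(1_U-1_U\circ T^{-1})$, with $U$ clopen and $\jmath U=U$.

For such a set $U$ we define an operator $E_U$ on real functions on half-edges. On the two half-edges of the edge $i$ it multiplies by $(-1,1)$ if $T^i\omega\in U$, and by $(1,-1)$ otherwise. Since $\jmath U=U$, it is odd. It is both pointwise and an edge operator, and
\[
f_{E_U}=-2(1_U-1_U\circ T^{-1}).
\]
All its edge blocks have signature zero. So Lemma \ref{LemBlocks} shows that $E_U$ is homotopic to $E_\emptyset$, and that $E_\emptyset$ is homotopic to $\Theta$.

For each term of the sum, add $E_U$ to one of $D,D'$ and $\Theta$ to the other, according to the sign. This makes the signature functions equal, and Lemma \ref{LemBlocks} applies.
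\end{proof}

\subsection{Proof of Proposition \ref{PropDeform}}
Part (2) follows from part (1) and Lemma \ref{LemPointwise}. We prove (1). The passage to half-edges is modelled on Bass's proof of the Ihara formula \cite{Bass}.

\emph{Step 1: making $\xi^\pm$ transverse to $L$.}
For each $\omega$, the matrices $h\in\Sp(2n,\R)$ such that both $h\xi^\pm(\omega)$ are transverse to $L$ form an open dense set. This set is the same for $\omega$ and $\iota\omega$. Since $X/\iota$ is compact and totally disconnected, there is a locally constant map $h:X\to\Sp(2n,\R)$, arbitrarily close to the identity, such that $h\circ\iota=h$ and $h(\omega)\xi^\pm(\omega)$ is always transverse to $L$. Put
\[
g_i=h(T^i\omega)\rho(\omega_i)h(T^{i+1}\omega)^{-1},\qquad \gr M_i^\pm=h(T^i\omega)\xi^\pm(T^i\omega).
\]
The matrix $g_i$ is close to $\rho(\omega_i)$, so it corresponds to a triple $(Z_i^+,B_i,Z_{i+1}^-)$ as in \eqref{EqGen}. Reversing the line replaces $g_i$ by its inverse. Hence
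\[
(\hat Hx)_i=(Z_i^+-Z_i^-)x_i+B_ix_{i+1}+B_{i-1}^\top x_{i-1}
\]
is odd and self-adjoint. It is as close to $H$ as we wish, so we may assume that it is homotopic to $H$.

\emph{Step 2: splitting $\hat H$ into an edge part and a vertex part.}
The matrix $g_i$ maps $\gr M_{i+1}^\pm$ to $\gr M_i^\pm$. Define $K_i$ and $K_i'$ by
\[
g_i^{-1}(x,M_i^+x)=(K_ix,M^+_{i+1}K_ix),\qquad g_i(x,M_{i+1}^-x)=(K_i'x,M_i^-K_i'x).
\]
Put
\[
A_i=M_i^+-M_i^-,\qquad C_i=\begin{pmatrix}Z_i^+-M_i^-&B_i\\B_i^\top&M_{i+1}^+-Z_{i+1}^-\end{pmatrix}.
\]
The matrix $A_i$ is invertible because $\xi^+$ and $\xi^-$ are transverse. Inserting the definitions of $K_i$ and $K_i'$ into \eqref{EqGen} gives
\[
C_i\begin{pmatrix}I&K_i'\\K_i&I\end{pmatrix}=\begin{pmatrix}A_i&0\\0&A_{i+1}\end{pmatrix}.
\]
Therefore $C_i$ is invertible and
\begin{equation}\label{EqCinv}
C_i^{-1}=\begin{pmatrix}A_i^{-1}&K_i'A_{i+1}^{-1}\\K_iA_i^{-1}&A_{i+1}^{-1}\end{pmatrix}.
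\end{equation}

Reversing the line exchanges $M^+$ with $M^-$ and $Z^+$ with $Z^-$, and it replaces $B$ by $-B^\top$. So the $A_i$ define an admissible pointwise operator $A$, and the $C_i$ define an admissible edge operator $C$. Let $\partial$ be the even operator from vertices to half-edges given by $(\partial x)_{(i,\pm)}=x_i$. Comparing entries, we find
\[
\hat H=\partial^*C\partial-A .
\]
Apply Lemma \ref{LemSchur} to each of the two diagonal blocks of $\left(\begin{smallmatrix}-A&\partial^*C\\C\partial&-C\end{smallmatrix}\right)$. This yields
\begin{equation}\label{EqTwoSchur}
\hat H\oplus(-C)\approx(-A)\oplus CYC,\qquad\text{where } Y=\partial A^{-1}\partial^*-C^{-1}.
\end{equation}

\emph{Step 3: contracting $Y$.}
By \eqref{EqCinv}, $Y$ is the case $t=1$ of the odd self-adjoint operator $Y_t$ given by
\begin{align*}
(Y_ty)_{(i+1,-)}&=A_{i+1}^{-1}y_{(i+1,+)}-tK_iA_i^{-1}y_{(i,+)},\\
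(Y_ty)_{(i,+)}&=A_i^{-1}y_{(i,-)}-tK_i'A_{i+1}^{-1}y_{(i+1,-)}.
\end{align*}
The first line is the operator $(1-t\mathcal K)A^{-1}$, where $(\mathcal Kx)_{i+1}=K_ix_i$, and the second line is its adjoint. By \eqref{EqDecay} the norms $\|\mathcal K^k\|$ decay exponentially. Hence $Y_t$ is admissible for $0\leq t\leq1$, and $Y_0$ is pointwise.

By Lemma \ref{LemBlocks} the operator $C$ is homotopic to a pointwise operator $C'$ of size $2n$. Then \eqref{EqTwoSchur} gives
\[
H\oplus(-C')\approx(-A)\oplus C'Y_0C'.
\]
Add $C'$ to both sides. The right side stays pointwise, and $(-C')\oplus C'$ is homotopic to $\Theta^{2n}$ by Lemma \ref{LemBlocks}.\qed

\section{Linearization}\label{SecLin}

\subsection{Local Operators as Schur Complements of Systems}
In this section we prove the following.

\begin{proposition}\label{PropLin}
\begin{enumerate}
\item For every admissible operator $P$ of size $N$ with locally constant coefficients there is an admissible system, of size congruent to $N$ modulo $2$, whose operator $H$ satisfies $\sigma_H=\sigma_P$.
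\item Suppose that the operators of two admissible systems satisfy $H\approx H'$. Then for some $k$ the two systems, each enlarged by the system of $\Theta^k$, are joined by a path of admissible systems.
\end{enumerate}
\end{proposition}

Write $[\,\cdot\,]$ for the indicator of a condition. Let $\mathcal D$ be the real span of the odd operators of size one
\begin{align*}
(e_sx)_i&=[\omega_i=s]\,x_i-[\omega_{i-1}^{-1}=s]\,x_i,\\
(t_sx)_i&=[\omega_i=s]\,x_{i+1}-[\omega_{i-1}^{-1}=s]\,x_{i-1}.
\end{align*}
We have $e_s^*=e_s$, $t_s^*=-t_{s^{-1}}$ and $\Delta=\sum z_se_s$. The operator \eqref{EqH} is $\sum_s(Z_s\otimes e_s+B_s\otimes t_s)$. Thus the operators of systems are exactly the self-adjoint matrices with entries in $\mathcal D$.

The map from systems to these matrices is linear and surjective. So a path of such matrices lifts to a path of systems, and the lifts of its endpoints can be prescribed.

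\begin{lemma}\label{LemSpan}
Every odd operator of size one with locally constant coefficients is a linear combination of monomials $d_1\Delta^{-1}d_2\cdots\Delta^{-1}d_k$ with $k\geq1$ and $d_j\in\mathcal D$.
\end{lemma}
\begin{proof}
Multiplying by $\Delta^{-1}$, we see that it suffices to show that the algebra $\mathcal E$ generated by $\Delta^{-1}\mathcal D$ contains all even operators of size one with locally constant coefficients. Note that $1=\Delta^{-1}\Delta\in\mathcal E$.

The operator $\Delta^{-1}e_s$ multiplies by a function of the unordered pair of labels at the vertex. This function is non-zero exactly when $s$ belongs to the pair. These functions separate the finitely many pairs, so $\mathcal E$ contains all functions of the pair, in particular $\Delta e_s$. Hence it contains $q_s=(\Delta e_s)(\Delta^{-1}t_s)=e_st_s$, which is given by
\[
(q_sx)_i=[\omega_i=s]\,x_{i+1}+[\omega_{i-1}^{-1}=s]\,x_{i-1}.
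\]
For a reduced word $u=s_1\cdots s_k$ put $q_u=q_{s_1}\cdots q_{s_k}$. If $u$ can be read along the line starting from the vertex $i$, in either direction, then $(q_ux)_i$ is the value of $x$ at the end of this path. Otherwise $(q_ux)_i=0$. In particular $q_uq_{u^{-1}}$ is the indicator that $u$ can be read.

An even operator with locally constant coefficients is a linear combination of operators of the following kind. Fix words $u,v$ of equal length with different first letters, and a prefix $g$ of $u$ or of $v$. Test whether $u$ and $v$ can both be read from the vertex, necessarily in opposite directions. If so, evaluate $x$ at the end of $g$. This operator is $q_uq_{u^{-1}}q_vq_{v^{-1}}q_g\in\mathcal E$.
\end{proof}

\begin{lemma}\label{LemHigman}
Let $\mathcal V$ be a finite dimensional space of odd self-adjoint operators of size $N$ with locally constant coefficients. There are
\begin{itemize}
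\item an upper triangular $M\times M$ matrix $W$ over $\mathcal D$, with all diagonal entries equal to $\Delta$,
\item a real $M\times N$ matrix $V$,
\item a linear map $U$ from $\mathcal V$ to the real $N\times M$ matrices,
\end{itemize}
such that $\Delta U(P)W^{-1}V\Delta=\frac12P$ for all $P\in\mathcal V$.
\end{lemma}
\begin{proof}
By Lemma \ref{LemSpan} we can write $P=\sum_jG_j(P)\otimes\mathfrak m_j$, with finitely many fixed monomials $\mathfrak m_j$ and real matrices $G_j(P)$ depending linearly on $P$.

For $\mathfrak m=d_1\Delta^{-1}\cdots\Delta^{-1}d_k$, let $W_{\mathfrak m}$ be the matrix of size $k+1$ with $\Delta$ on the diagonal and $-d_1,\dots,-d_k$ just above it. The upper right entry of $W_{\mathfrak m}^{-1}$ is $\Delta^{-1}\mathfrak m\Delta^{-1}$.

Take $W=\bigoplus_jI_N\otimes W_{\mathfrak m_j}$. Let $U(P)$ have $\frac12G_j(P)$ in the first block of the $j$-th summand, let $V$ have $I_N$ in the last block of each summand, and let all other entries be zero.
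\end{proof}

\subsection{Proof of Proposition \ref{PropLin}}
Take $\mathcal V,W,V,U$ as in Lemma \ref{LemHigman}. For the operator $H$ of a system of size $N$ and for $P\in\mathcal V$ put
\[
\mathcal L(H,P)=\begin{pmatrix}H&\Delta U(P)&\Delta V^\top\\ \Delta U(P)^\top&0&-W^*\\ \Delta V&-W&0\end{pmatrix}.
\]
This is a self-adjoint matrix over $\mathcal D$, hence the operator of a system of size $N+2M$.

Let $c$ be its lower right block of size $2M$. It has a local inverse, because $W$ is triangular. Scale the off-diagonal entries of $W$ to zero, and then deform $\left(\begin{smallmatrix}0&-I\\-I&0\end{smallmatrix}\right)$ to a diagonal matrix. This joins $c$ to $\Theta^M$ through admissible systems. The Schur complement of $c$ in $\mathcal L(H,P)$ is
\begin{equation}\label{EqSchurLin}
H+\Delta U(P)W^{-1}V\Delta+\bigl(\Delta U(P)W^{-1}V\Delta\bigr)^*=H+P .
\end{equation}

For (1) take $\mathcal V=\R P$. By Lemma \ref{LemSchur}, $\mathcal L(0,P)$ is admissible and homotopic to $P\oplus\Theta^M$.

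For (2) we may add copies of $\Theta$ and assume that there is a homotopy $P_t$ from $H$ to $H'$. We can approximate coefficients by locally constant ones and then take the odd self-adjoint part. So we may assume that $P_t$ is piecewise linear in $t$, with locally constant coefficients.

Put $H_t=(1-t)H+tH'$. The operators $P_t-H_t$ span a finite dimensional space $\mathcal V$, and they vanish for $t=0,1$. By \eqref{EqSchurLin}, $\mathcal L(H_t,P_t-H_t)$ is a path of admissible systems from $\mathcal L(H,0)$ to $\mathcal L(H',0)$.

At the two ends $U=0$, so the Schur complement does not depend on $V$. Scaling $V$ to zero joins the ends to $H\oplus c$ and $H'\oplus c$. Finally deform $c$ to $\Theta^M$.\qed

\section{Classification and Realization}\label{SecMain}

\subsection{From Systems to Representations}
A path of admissible systems need not be regular. We repair this by one more stabilization.

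The absolute value of $\Delta$ is at least $1$. So a system is admissible whenever $Z_s=z_s\diag(\pm1,\dots,\pm1)$, with signs independent of $s$, and $\|B_s\|\leq\frac14$. In particular the $2^{r+1}$ systems of size one with
\[
Z_s=\pm z_s,\qquad B_{a_i}=\pm\tfrac14
\]
define Schottky representations, which we call \emph{standard}. We let $\tau$ be the direct sum of all of them.

Since $\Sp(2n,\R)$ is connected, conjugate Anosov representations lie in the same component. In particular the order of direct summands does not matter.

\begin{lemma}\label{LemWall}
Let $(Z_s(t),B_s(t))$, $0\leq t\leq1$, be a path of admissible systems of size $N$. Suppose that its ends are regular, with representations $\rho_0$ and $\rho_1$, and that $\det B_{a_i}(0)$ and $\det B_{a_i}(1)$ have the same sign for all $i$. Then $\rho_0\oplus\tau'$ and $\rho_1\oplus\tau'$ lie in the same component of $\A_{2N}$, for a sum $\tau'$ of standard representations.
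\end{lemma}
\begin{proof}
For $\epsilon>0$ put $\delta=\epsilon t(1-t)$, and consider the systems of size $2N$ given by
\[
\hat Z_s=\begin{pmatrix}Z_s(t)&0\\0&z_sI\end{pmatrix},\qquad
\hat B_{a_i}=\begin{pmatrix}B_{a_i}(t)&-\delta I\\ \delta I&\epsilon B_{a_i}(t)^\top\end{pmatrix}.
\]
For $\epsilon=0$ they are admissible, hence they are admissible for all $t$ if $\epsilon$ is small. They are regular for all $t$, because
\[
\det\hat B_{a_i}=\det\bigl(\epsilon B_{a_i}(t)B_{a_i}(t)^\top+\delta^2I\bigr)>0 .
\]
By Proposition \ref{PropFormula} they define a path in $\A_{2N}$.

At $t=0,1$ the representation is the sum of $\rho_t$ and the representation of the system $(z_sI,\epsilon B_s(t)^\top)$. Among invertible matrices of norm at most $\frac14$ we can deform $\epsilon B_{a_i}(t)^\top$ to $\frac14\diag(\pm1,1,\dots,1)$. By assumption the sign is the same at both ends.
\end{proof}

\subsection{Proof of Theorem \ref{ThmClass}}
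Clearly (4) implies (1). Next, (1) implies (2), because the rotation number modulo $2\Hom(F,\Z)$ is additive and constant on components.

Two homogeneous quasimorphisms define the same bounded class if and only if they differ by a homomorphism. For rotation numbers of Anosov representations this homomorphism is integral. By \eqref{EqSign} it is even if and only if the signs in (3) agree. So (2) and (3) are equivalent.

Now assume (2). After a small perturbation $\rho$ and $\rho'$ are regular. Let $H,H'$ be their operators and $\mu,\mu'$ their homomorphisms. By \eqref{EqFormula} and Lemma \ref{LemMu},
\[
\sigma_H-\sigma_{H'}=\mu-\mu'\in2\Hom(F,\Z).
\]

We first make this difference zero. Let $j$ be a standard representation. Conjugating $j$ leaves $\rot_j$ unchanged, and it amounts to replacing $L$ by another point $\ell$ of the projective line. The number $m(\tilde j(a_i)\tilde\ell,\tilde\ell)$ takes the two values $2\rot_j(a_i)\pm1$ on the two arcs between the fixed points of $j(a_i)$. The fixed points of different generators are distinct.

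Choosing $\ell$ just before and just after a fixed point of $j(a_i)$, we obtain two regular conjugates of $j$ whose homomorphisms $\mu$ differ by $2h_{a_i}$. Add one of them to $\rho$ and the other to $\rho'$. The rotation numbers remain equal, and $\mu-\mu'$ changes by $\pm2h_{a_i}$, with the sign of our choice. Both representations have been enlarged by the same standard representation, up to deformation. After finitely many such steps we may assume that
\[
\sigma_H=\sigma_{H'}\qquad\text{and}\qquad\mu=\mu'.
\]

By Proposition \ref{PropDeform} we have $H\approx H'$. By Proposition \ref{PropLin} the two systems, enlarged by $\Theta^k$, are joined by a path of admissible systems. We extend this path at both ends by increasing the matrices $B_{a_i}$ of the summand $\Theta^k$ from $0$ to $\frac14I$. The new ends are the systems of $\rho\oplus\tau''$ and $\rho'\oplus\tau''$, where $\tau''$ is a sum of standard representations.

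Since $\mu=\mu'$, Lemma \ref{LemMu} shows that the determinants of the $B_{a_i}$ have the same signs at both ends. So Lemma \ref{LemWall} applies. Altogether, $\rho$ and $\rho'$ lie in the same component after adding the same sum of standard representations to both. This sum is a direct summand of $\tau^{\oplus k}$ for all large $k$, which proves (4).\qed

\subsection{Proof of Theorem \ref{ThmReal}}
Let $n$ be even and $\rho\in\A_n$. We may assume that $\rho$ is regular. By Proposition \ref{PropDeform} we have $\sigma_H=\sigma_D$ for a pointwise operator $D$ of size $5n$. As $n$ is even, $\frac12f_D\in\mathcal C$ and $\frac12\mu\in\Hom(F,\Z)$. So \eqref{EqFormula} and Lemma \ref{LemCount} give $\rot_\rho\in\B$.

Conversely, let $\phi\in\B$ and write $\phi(w)=f[w]$ with $f\in\mathcal C$. Choose an even number $N\geq2\max|f|$, $N>0$. On a clopen fundamental domain for $\iota$, choose locally constant diagonal matrices of size $N$ with entries $\pm1$ and signature $-2f$. They extend to a pointwise admissible operator $D$ with $\sigma_D=-2\phi$.

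Proposition \ref{PropLin} gives an admissible system of even size with $\sigma_H=-2\phi$. Perturb it slightly to make it regular. Then add the system with
\[
Z_s=z_s\diag(1,-1),\qquad B_{a_i}=\tfrac14\diag(\pm1,1).
\]
It is homotopic to $\Theta$, so $\sigma_H$ does not change. By Lemma \ref{LemMu} we can choose the signs, and then the lift, so that $\mu=0$. By Proposition \ref{PropFormula} the resulting representation is Anosov and has rotation number $\phi$.

For odd $n$, let $j_0$ be the Schottky representation with rotation number $\phi_0$. Its conjugate $\bar j_0$ by $\diag(1,-1)$ has rotation number $-\phi_0$. Adding $\bar j_0$ or $j_0$ reduces the two implications to the even case.\qed

\section{Applications}\label{SecApp}

\subsection{The Group of Stable Components}
Direct sum makes $\bigsqcup_n\pi_0(\A_n)$ a commutative semigroup.

\begin{corollary}
The map $\rho\mapsto(n,\rot_\rho-n\phi_0)$ identifies the Grothendieck group of this semigroup with $\Z\oplus\bigl(\B/2\Hom(F,\Z)\bigr)$.
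\end{corollary}
\begin{proof}
Theorem \ref{ThmReal} gives $2\phi_0\in\B$ and shows that the map takes values in the stated group. It is injective by Theorem \ref{ThmClass}. The image contains $(1,0)$, the value at $j_0$, and $(1,-2\phi_0)$, the value at $\bar j_0$. For every $\phi\in\B$ it contains $(n,\phi-n\phi_0)$ for some even $n$, hence it contains $(0,\phi)$.
\end{proof}

\subsection{Stable Commutator Length}
Let $\bar\psi$ denote the homogenization of a quasimorphism $\psi$. We use Bavard duality in the following form (\cite{Bav}; see \cite[Lemma 2.58, Theorem 2.70 and its proof]{scl}). One has $\df(\bar\psi)\leq2\df(\psi)$, and for $w\in[F,F]$
\begin{equation}\label{EqBavard}
\scl(w)=\sup_\psi\frac{\bar\psi(w)}{4\df(\psi)}=\sup_\psi\frac{\bar\psi(w)}{2\df(\bar\psi)},
\end{equation}
where $\psi$ ranges over the quasimorphisms with non-zero denominator.

Approximation by counting quasimorphisms goes back to Grigorchuk \cite{Gri}. We need control of the defect, so we include a short proof, without claiming novelty.

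\begin{lemma}\label{LemApprox}
Let $\psi$ be a quasimorphism on $F$, let $w\in F$ and let $\epsilon>0$. There is a finite rational combination $\phi$ of the $h_u$ with $|\phi(w)-\bar\psi(w)|<\epsilon$ and $\df(\phi)\leq2\df(\psi)+\epsilon$.
\end{lemma}
\begin{proof}
We may assume that $w$ is cyclically reduced. Replacing $\psi(g)$ by $\frac12(\psi(g)-\psi(g^{-1}))$, we may also assume that $\psi$ is antisymmetric.

Mark each vertex of the Cayley tree independently with probability $\delta\in(0,1)$. The marks cut a geodesic into blocks. Let $\psi_\delta(g)$ be the expected sum of $\psi$ over the blocks of $[1,g]$. Use the same marks on the three sides of a geodesic triangle. Then all blocks cancel, except possibly three central ones which again form a triangle. Hence $\df(\psi_\delta)\leq\df(\psi)$. The homogenization is
\[
\bar\psi_\delta=\tfrac12\sum_uc_uh_u,\qquad c_u=\delta^2(1-\delta)^{|u|-1}\psi(u).
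\]
For subwords $u$ of $w^\infty$ we have $\psi(u)=\bar\psi(w)|u|/|w|+O(1)$. Therefore $\bar\psi_\delta(w)=\bar\psi(w)+O(\delta)$.

Fix a small $\delta$. At most $3k$ subwords of length $k$ on the sides of a triangle cross its centre. So the terms with $|u|=k$ together have defect at most $6k\max_{|u|=k}|c_u|$, and their value at $w$ is at most $|w|\max_{|u|=k}|c_u|$ in absolute value. Both bounds are summable in $k$, because $\psi(u)=O(|u|)$. Truncate the series and approximate the remaining coefficients by rationals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmScl}]
By \eqref{EqBavard} the supremum is at most $\scl(w)$. By \eqref{EqBavard} and Lemma \ref{LemApprox}, $\scl(w)$ is the supremum of $\phi(w)/(2\df(\phi))$ over the finite rational combinations $\phi$ of the $h_u$ with $\df(\phi)\neq0$. The ratio is invariant under positive scaling, so we may take $\phi\in\B$.

By Theorem \ref{ThmReal}, $\phi=\rot_\rho$ for an Anosov representation $\rho$. Zariski dense representations are dense in $\Hom(F,\Sp(2n,\R))$, and $\rot_\rho$ is locally constant on the open set $\A_n$. So $\rho$ can be chosen Zariski dense.
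\end{proof}

\end{document}
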